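\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Fourier restriction on simple Lie groups]{Fourier restriction theorem on simple Lie groups and a sharp Hilbert--Schmidt form of the Kunze--Stein phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Tomas--Stein restriction theorem for the operator valued Fourier transform on a noncompact simple Lie group $G$ of arbitrary rank. The inequality $\|\pi(f)\|_{\HS}\le C\|f\|_{L^p(G)}$ holds, with one constant for all irreducible tempered representations $\pi$, if and only if $\frac{4h+4}{3h+4}\le p<2$, where $h$ is the Coxeter number. For a single minimal principal series the exact range is $2<p'\le 2\dim G/\dim N$. The proof rests on an endpoint estimate for convolution with the inverse square root of the Weyl discriminant. We deduce the sharp Schatten class form of the Kunze--Stein phenomenon and a restriction theorem for regular coadjoint orbits.
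\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected noncompact simple Lie group with finite center. The Fourier transform of $f\in L^1(G)$ at a unitary representation $\pi$ is the operator
$$\pi(f)=\int_G f(g)\pi(g)\,dg.$$
Notation not explained here is collected in section 2. The Plancherel theorem expresses $\|f\|_2^2$ as an integral of $\|\pi(f)\|_{\HS}^2$ over the irreducible tempered representations. Thus the Hilbert--Schmidt norm of $\pi(f)$ plays the part which in $\R^n$ is played by the $L^2$ norm of $\widehat f$ on a sphere. The restriction problem on $G$ asks for which $p$ one has
\begin{equation}\label{rest}
\|\pi(f)\|_{\HS}\le C\|f\|_{L^p(G)}\qquad\text{for all } f\in L^1(G)\cap L^p(G).
\end{equation}

For functions on the symmetric space $G/K$ the answer is known. If $f$ is right $K$-invariant and $\pi_\lambda$ is a unitary class one principal series representation, then $\pi_\lambda(f)$ has rank at most one. Its norm is the $L^2(K/M)$ norm of the Helgason Fourier transform $\widetilde f(\lambda,\cdot)$, and \eqref{rest} holds for every $1\le p<2$ (see \cite{Co,LR,KRS}). In real rank one and for $\lambda\neq0$, Kumar \cite{Ku} proved the end point version, with the $L^{2,1}(G/K)$ norm on the right. He obtained it from a weak $L^2$ estimate for the Poisson transform.

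For a general function on $G$ the operator $\pi(f)$ has infinite rank. The Kunze--Stein phenomenon \cite{KS,Co} bounds its \emph{operator} norm by $C_p\|f\|_p$ for $1\le p<2$, and Ionescu \cite{Io} found an end point form of this phenomenon in real rank one. Inequalities for the individual matrix entries of $\pi(f)$ on $SL(2,\R)$ are given in \cite{KRR}. None of these results controls the Hilbert--Schmidt norm. The difficulty can be seen in the formula
\begin{equation}\label{TT}
\|\pi(f)\|_{\HS}^2=\int_G\int_G\overline{f(x)}f(x')\,\Theta_\pi(x^{-1}x')\,dx\,dx',\qquad f\in C_c^\infty(G),
\end{equation}
where $\Theta_\pi$ is the character of $\pi$. On $G/K$ the kernel is a spherical function, which is smooth and decays exponentially. The character is singular along a noncompact variety and is constant on conjugacy classes.

Glazer, Gordon and Hendel \cite{GGH} showed that $\Theta_\pi\in L^t_{\rm loc}$ for $t<1+2/h$, where $h$ is the Coxeter number of $\g_\C$. By Young's inequality this gives \eqref{rest} for $p'<2+4/h$, for functions supported in a fixed compact set. We know of no earlier determination of the range of \eqref{rest}, even for $SL(2,\R)$. Our main result is the following.

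\begin{Theorem}\label{main}
Let $1\le p\le\infty$.
\begin{enumerate}
\item[i)] The inequality \eqref{rest} holds for all irreducible tempered representations $\pi$ of $G$, with a constant depending only on $G$ and $p$, if and only if
$$\frac{4h+4}{3h+4}\le p<2,\qquad\text{that is,}\qquad 2<p'\le 4+\frac4h .$$
\item[ii)] Let $\pi$ be a unitary principal series representation induced from a minimal parabolic subgroup $MAN$. Then \eqref{rest} holds for this $\pi$ if and only if
$$2<p'\le \frac{2\dim G}{\dim N}.$$
\end{enumerate}
\end{Theorem}

For $SL(n,\R)$ and $SL(n,\C)$ both ranges are $2<p'\le4+4/n$. For $SO_0(n,1)$ the range in ii) is $2<p'\le n(n+1)/(n-1)$. Thus, unlike $G/K$, the group has a critical exponent of Tomas--Stein type.

In the orbit method a representation corresponds to a coadjoint orbit. For $SL(2,\R)$ these orbits are the cones and hyperboloids in $\R^3$, and our exponent $p=6/5$ is the one found by Strichartz \cite{St} for those surfaces. In higher rank the orbits are noncompact and have higher codimension. They should be distinguished from the compact orbits of $K$, for which the Tomas--Stein theorem is due to Mockenhaupt \cite{Mo} and, at the end point, to Harris, Hou and Huang \cite{HHH}.

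We prove the end point of Theorem \ref{main} without using oscillation. Characters are dominated by positive kernels which are sums over the fixed points of $g$ on a complex flag variety. We estimate these kernels by a Schur test modelled on the work of Gressman \cite{Gr}, which in turn builds on Guth \cite{Gu} and Zhang \cite{Zh}. Two things have to be supplied. One is a uniform bound for a family of integrals over the flag variety, which we derive from Berndtsson's convexity theorem \cite{Be}. The other is a way to use this complex bound on the real group, where the fixed points need not be real. The exponents near $2$ then come from analytic continuation in the parameter of the representation, an idea which goes back to \cite{KS}.

\section{Notation and Preliminaries}
Let $\g$ be the Lie algebra of $G$, let $d=\dim G$, and let $\mathbf G$ be the adjoint group of $\g_\C$. Either $\g_\C$ is simple, or it is the sum of two isomorphic simple ideals which are exchanged by complex conjugation. Let $h$ be the Coxeter number of these ideals, $r$ the rank of $\g_\C$, and $m_0$ the number of positive roots. Then $m_0=rh/2$ and $d=r(h+1)$. For $0\le m\le m_0$ we define $p_m$ by
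$$\frac1{p_m}=1-\frac m{2d}.$$
Thus $1\le p_m\le p_{m_0}<2$, $p_m'=2d/m$ and $p_{m_0}'=4+4/h$.

The Weyl discriminant $D(g)$ is the coefficient of $t^r$ in $\det(t+1-\Ad g)$. We call $g$ regular if $D(g)\ne0$; almost every $g$ is regular. For such $g$ the element $\Ad g$ lies in a unique maximal torus of $\mathbf G$. For a root $\beta$ of this torus put $w_\beta(g)=|\beta(g)|^{-1/2}|1-\beta(g)|$. Then $w_\beta=w_{-\beta}$ and $|D(g)|^{1/2}=\prod_{\beta>0}w_\beta(g)$. We also put
$$\sigma(g)=\max_\beta\big|\log|\beta(g)|\big|.$$

A \emph{flag variety} $Y$ is a conjugacy class of parabolic subalgebras $\q_y$ of $\g_\C$. It is a Fano manifold on which $G$ acts through $\Ad$. We have $T_yY=\g_\C/\q_y$, and $X(y)$ denotes the image of $X\in\g_\C$ in this space. The fixed points of a regular element $g$ are those of its maximal torus, so their number is finite and independent of $g$. Writing $g_y$ for the complex linear differential at a fixed point $y$, we define
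\begin{equation}\label{kappa}
\kappa_Y(g)=\sum_{gy=y}\frac{|\det g_y|^{1/2}}{|\det(1-g_y)|}=\sum_{gy=y}\ \prod_{\g_\beta\not\subset\q_y}w_\beta(g)^{-1}.
\end{equation}
We call $Y$ \emph{balanced} if $\g_\C$ is simple, or if the two factors of $Y$ have the same dimension. The variety $\mathcal B$ of Borel subalgebras is balanced. It has dimension $m_0$, and $\kappa_{\mathcal B}$ is a constant multiple of $|D|^{-1/2}$. If $P=MAN$ is a parabolic subgroup of $G$, the class $Y_P$ of its complexified Lie algebra is also balanced. It has complex dimension $\dim N$, and it contains $G/P$ as a totally real submanifold.

We next recall some representation theory (see \cite{Kn,Wa}). Let $P=MAN$ be a cuspidal parabolic subgroup; the case $P=G$ is allowed. For a discrete series representation $\delta$ of $M$ and $\lambda\in\fa_\C^*$ let $\pi_{\delta,\lambda}$ be the representation obtained from $\delta\otimes e^{i\lambda}$ by normalized induction. Every irreducible tempered representation is a direct summand of some $\pi_{\delta,\lambda}$ with $\lambda\in\fa^*$. The character of $\pi_{\delta,\lambda}$ is the locally integrable function \cite{Hi}
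\begin{equation}\label{char}
\Theta_{\delta,\lambda}(g)=\sum_{y\in G/P,\ gy=y}\frac{|\det g_y|^{1/2}}{|\det(1-g_y)|}\,\Theta_\delta(\gamma_y)\,e^{i\lambda(\log a_y)},
\end{equation}
where $y=xP$ and $x^{-1}gx\in\gamma_ya_yN$ with $\gamma_y\in M$, $a_y\in A$. The fraction in \eqref{char} equals $|D_M(\gamma_y)|^{1/2}|D(g)|^{-1/2}$, where $D_M$ is the discriminant of $M$.

By Harish-Chandra's theorem, $|D_M|^{1/2}|\Theta_\delta|\le C$ (see \cite{HC1,Va,He}). The constant is independent of $\delta$, because the integer coefficients in his character formula depend only on Weyl chambers, and the exponentials which occur have modulus at most one. Moreover $|\log a_y|\le C\sigma(g)$, since $\Ad\gamma_y$ has determinant of modulus one on each root space of $\fa$. Hence there are $C,\varepsilon_0>0$, depending only on $G$, such that
\begin{align}
|\Theta_{\delta,\lambda}(g)|&\le C|D(g)|^{-1/2}&&\text{if }\lambda\in\fa^*,\label{real}\\
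|\Theta_{\delta,\lambda}(g)|&\le C|D(g)|^{-1/2}e^{\sigma(g)/2}&&\text{if }|\operatorname{Im}\lambda|\le\varepsilon_0.\label{tube}
\end{align}

From the Plancherel theorem \cite{HC2,HW} we need only that, for each $\delta$,
\begin{equation}\label{planch}
\int_{\fa^*}\|\pi_{\delta,\lambda}(f)\|_{\HS}^2\,\min\{1,\operatorname{dist}(\lambda,\mathcal W)\}^{k_0}\,d\lambda\le C\|f\|_2^2 .
\end{equation}
Here $\mathcal W$ is the union of the root hyperplanes in $\fa^*$, and $C,k_0$ depend only on $G$. For $P=G$ this is to be read as $\|\delta(f)\|_{\HS}^2\le C\|f\|_2^2$. Indeed, up to a factor which is bounded below, the Plancherel density is the product of the numbers $|\langle\Lambda_\delta+i\lambda,\beta\rangle|$ over the positive roots, with an additional factor of size at least $\tanh(c|\langle\lambda,\beta\rangle|)$ for each real root. The factors belonging to imaginary roots are bounded below, because the Harish-Chandra parameter $\Lambda_\delta$ is regular and lies in a fixed lattice.

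For semialgebraic sets we refer to \cite{BCR}. A bound for the \emph{complexity} of a semialgebraic map is a bound for the number and the degrees of the polynomials which describe its graph. The members of a semialgebraic family have bounded complexity, and a semialgebraic map is smooth almost everywhere on its domain.

If $u=(u^1,\dots,u^m)$ is a smooth map from a $d$-dimensional manifold to $\R^m$ and $\omega=(X_1,\dots,X_d)$ is a basis of a tangent space, we write
$$\|du\|_\omega^2=\sum_{I}\big|\det\big(du^j(X_i)\big)_{i\in I,\ j\le m}\big|^2 .$$
Here and below $I$ runs over the $m$-element subsets of $\{1,\dots,d\}$. For the standard basis of $\R^d$ we write $\|du\|$. We shall use the following three results.

\begin{Theorem}[{\cite[Lemma 1]{Gr}}]\label{gressman}
Let $\psi\ge0$ be an integrable Borel function on $[-1,1)^d$. There are a Borel field of bases $\omega^x$ with $|\det\omega^x|=1$ and a Borel function $\widetilde\psi\ge0$, equal to $\psi$ almost everywhere, such that every polynomial map $\mathsf P:\R^d\to\R^m$, $1\le m\le d$, satisfies
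$$\int_{\Sigma}\widetilde\psi^{\,1-m/d}\,\frac{\|d\mathsf P\|_{\omega^x}}{\|d\mathsf P\|}\,d\mathcal H^{d-m}\le C_d\,\|\psi\|_1^{1-m/d}\prod_{j=1}^m\deg\mathsf P^j .$$
Here $\Sigma$ is the set of points of $[-1,1)^d$ at which $\mathsf P=0$ and $\|d\mathsf P\|>0$.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.1]{Be}}]\label{berndtsson}
Let $Y$ be a Fano manifold. Let $e^{-\phi_t}$, $t\in\C$, be smooth volume forms on $Y$ which depend only on $\operatorname{Re}t$, and suppose that the local weights $\phi_t(y)$ are plurisubharmonic in $(t,y)$. Then $-\log\int_Ye^{-\phi_t}$ is a convex function of $t\in\R$.
\end{Theorem}

\begin{Theorem}[{\cite{AK}, \cite[Theorem 1.1]{ADK}}]\label{toroidal}
Let $\varphi:\mathcal X\to B$ be a surjective morphism of complex projective varieties, with $\dim\mathcal X=n$ and $\dim B=n-m$. Let $Z\subset\mathcal X$ be a proper Zariski closed subset. Then there are a smooth projective variety $\mathcal X'$ and a birational morphism $\mathcal X'\to\mathcal X$ which identifies a dense Zariski open set $\Omega\subset\mathcal X'$ with an open subset of $\mathcal X\setminus Z$, with the following property.

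Every point of $\mathcal X'$ is the center of a coordinate polydisc $\Delta$ such that $\Delta\setminus\Omega=\{z_1\cdots z_k=0\}$ for some $k\ge0$. Put $\ell_i=\log z_i$ for $i\le k$ and $\ell_i=z_i$ for $i>k$. There is an $m$-dimensional subspace $L\subset\R^n$ such that, in the coordinates $\ell$ on $\Delta\cap\Omega$, the map $\varphi$ is constant along the translates of $L_\C$.
\end{Theorem}

In \cite{ADK} the conclusion is that, after $B$ is also modified, $\varphi$ is given locally by monomials in uniformizing parameters. These parameters may be taken convergent (see section 2 there). Our form follows by writing each parameter which is a unit as a constant times $e^{z_i}$, and taking for $L$ the kernel of the matrix of exponents.

Constants denoted by $C$ and $c$ are positive and may change from line to line. We write $U\asymp V$ if $cV\le U\le CV$.

\section{Proof of Theorem \ref{main}}
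Both end points in Theorem \ref{main} come from the following convolution inequality.

\begin{Proposition}\label{conv}
Let $Y$ be a balanced flag variety of complex dimension $m$. Then, for all measurable $f\ge0$ on $G$,
$$\int_G\int_Gf(x)f(x')\,\kappa_Y(x^{-1}x')\,dx\,dx'\le C\|f\|_{p_m}^2 .$$
\end{Proposition}

If $m=0$ then $\kappa_Y=1$ and there is nothing to prove, so let $m\ge1$. The kernel $\kappa_Y$ depends only on $\Ad g$, and the center of $G$ is finite. In proving the proposition we may therefore assume that $G=\Ad G$, which is a semialgebraic subset of $\operatorname{End}\g$.

Fix a volume element on $\g$ which gives the Haar measure. Let $S\cong SL(d,\C)$ be the variety of bases $\omega=(X_1,\dots,X_d)$ of $\g_\C$ of determinant one, and let $S_\R\cong SL(d,\R)$ consist of those which lie in $\g$. For $\omega\in S$ and $I=\{i_1<\dots<i_m\}$ put
$$s_I^\omega(y)=X_{i_1}(y)\wedge\dots\wedge X_{i_m}(y)\in\Lambda^m_\C T_yY .$$
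These holomorphic sections have no common zero. Hence there is a unique Hermitian norm $\nu_\omega$ on the line $\Lambda_\C^mT_yY$ such that
\begin{equation}\label{nu}
\sum_I\nu_\omega\big(s_I^\omega(y)\big)^2=1 .
\end{equation}
Its square $\nu_\omega^2$ is a volume form on $Y$. We need three lemmas.

\begin{Lemma}\label{volume}
$\sup_{\omega\in S}\int_Y\nu_\omega^2<\infty$.
\end{Lemma}

\begin{proof}
Let $\mathbf U$ be a maximal compact subgroup of $\mathbf G$. Fix a $\mathbf U$-invariant Hermitian product on $\g_\C$, scaled so that its orthonormal bases have determinant of modulus one. The norm $\nu_\omega$ does not change when $\omega$ is multiplied by a unitary matrix. By the singular value decomposition we may therefore suppose that $X_i=e^HE_i$, where $H$ is self-adjoint, $\tr H=0$, and $E=(E_i)$ is an orthonormal basis with $HE_i=\lambda_iE_i$.

For $t\in\C$ let $e^{-\phi_t}$ be the volume form attached to the basis $(e^{tH}E_i)$. In local coordinates
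$$\phi_t=\log\sum_I\big|e^{t\lambda_I}s_I^E\big|^2,\qquad\lambda_I=\sum_{i\in I}\lambda_i .$$
This is plurisubharmonic in $(t,y)$ and depends only on $\operatorname{Re}t$. By Theorem \ref{berndtsson} the function $\mathcal F(t)=-\log\int_Ye^{-\phi_t}$ is convex on $\R$.

Let $\Pi_y$ be the orthogonal projection of $\g_\C$ onto $\q_y^\perp\cong T_yY$. For real $t$ the Cauchy--Binet formula gives
$$e^{\phi_t-\phi_0}=\det\big(\Pi_ye^{2tH}|_{\q_y^\perp}\big),\qquad\text{so}\qquad \partial_t\phi_t\big|_{t=0}=2\tr(H\Pi_y).$$
The form $e^{-\phi_0}$ is $\mathbf U$-invariant and does not depend on $E$. The mean of $\Pi_y$ with respect to it commutes with $\mathbf U$, and is therefore a scalar on each simple ideal. Since $Y$ is balanced, taking traces shows that this scalar is $m/d$ on each ideal. Thus $\mathcal F'(0)=2(m/d)\tr H=0$. By convexity $\mathcal F(1)\ge\mathcal F(0)$, that is, $\int_Y\nu_\omega^2\le\int_Ye^{-\phi_0}$.
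\end{proof}

The next lemma turns this bound into a pointwise estimate which can be applied to real $m$-dimensional subspaces of $T_yY$. Monomialization is also used in the appendix of \cite{KO} to pass from complex to real integrability.

\begin{Lemma}\label{dominate}
There are a dense Zariski open set $\Omega\subset S\times Y$, a smooth semialgebraic map $\Phi:\Omega\to[-1,1]^{n_1}$ for some $n_1$, and a constant $C$ with the following property. For $(\omega,y)\in\Omega$ and $v_1,\dots,v_m\in T_yY$,
\begin{equation}\label{dom}
\nu_\omega(v_1\wedge\dots\wedge v_m)\le C\sum_J\big|\det\big(d_y\Phi^j(v_i)\big)_{j\in J,\ i\le m}\big| ,
\end{equation}
where $J$ runs over the $m$-element subsets of $\{1,\dots,n_1\}$. On the right $T_yY$ is regarded as a real vector space.
\end{Lemma}

\begin{proof}
Let $\overline S$ be a projective closure of $S$. We apply Theorem \ref{toroidal} to the projection $\overline S\times Y\to\overline S$. For $Z$ we take the union of $(\overline S\setminus S)\times Y$ with the zero sets of all those sections $s_I$ and $s_I-s_{I'}$ on $S\times Y$ which do not vanish identically. We obtain $\Omega\subset\mathcal X'$.

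Consider one of the polydiscs $\Delta$, with its subspace $L$; we may assume that its radius is less than one. The translates of $L_\C$ have dimension $m$, so they are open pieces of the fibres $\{\omega\}\times Y$. Regard the vectors of a basis of $L$ as constant vector fields in the coordinates $\ell$, and let $\xi$ be their exterior product. It is holomorphic on $\Delta$, and it spans $\Lambda_\C^mT_yY$ at each point of $\Delta\cap\Omega$.

Each of the functions $s_I/\xi$ and $(s_I-s_{I'})/\xi$ is either zero, or meromorphic on $\Delta$ with no zeros or poles outside $\{z_1\cdots z_k=0\}$. In the second case it is a unit times a Laurent monomial in $z_1,\dots,z_k$. If two such functions have a difference of the same form, then their exponents are comparable in the coordinatewise order \cite[Lemma 4.7]{BM}. Hence one of the $s_I/\xi$ has the smallest exponent. By \eqref{nu} there is $b\in\mathbb Z^k$ such that, on a smaller polydisc $\Delta'$,
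\begin{equation}\label{mono}
\nu_\omega(\xi)\asymp|z^b|=|z_1|^{b_1}\cdots|z_k|^{b_k}.
\end{equation}
On a translate of $L_\C$ the form $\nu_\omega^2$ is a constant times $\nu_\omega(\xi)^2$ times Lebesgue measure. We now use Lemma \ref{volume} twice. Let $\Delta''$ be a polydisc with the same center which is relatively compact in $\Delta'$.

First, let $z\in\Delta''\cap\Omega$. For a small fixed $c$ the set $\{\ell(z)+v:v\in L_\C,\ |v|<c\}$ is mapped injectively into one fibre, and its image lies in $\Delta'$. Its $\nu_\omega^2$-volume is comparable to $|z^b|^2$. Therefore $|z^b|$ is bounded on $\Delta''\cap\Omega$, and so all $b_i\ge0$.

Second, let $I_0=\{i\le k:b_i=0\}$. We claim that no unit vector $v_0\in L$ is supported in $I_0$. Suppose that there is one. Take $z_i=e^{-T}$ for $i\in I_0$, and give the other coordinates fixed small nonzero values. For large $T$ the set
$$\{\ell(z)+\tau v_0+v:\ \tau\in\R,\ |\tau|\le T/2,\ v\in L_\C,\ |v|<c\}$$
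is again mapped injectively into one fibre inside $\Delta'$, since the imaginary parts vary by less than $2c$. By \eqref{mono}, $\nu_\omega(\xi)$ is bounded below on it, independently of $T$. Its $\nu_\omega^2$-volume therefore tends to infinity with $T$. This contradicts Lemma \ref{volume} and proves the claim.

By the claim there is a set $J_0$ of $m$ indices, disjoint from $I_0$, such that the $\ell_i$ with $i\in J_0$ are coordinates on $L$. Put $dz_{J_0}=\bigwedge_{i\in J_0}dz_i$. Since $b_i\ge1$ for $i\in J_0$, $i\le k$, and the other $b_i$ are nonnegative,
$$|dz_{J_0}(\xi)|=c\prod_{i\in J_0,\ i\le k}|z_i|\ge c\,|z^b|\ge c\,\nu_\omega(\xi).$$
Hence on $\Delta''\cap\Omega$ we have $\nu_\omega(v_1\wedge\dots\wedge v_m)\le C|dz_{J_0}(v_1,\dots,v_m)|$ for all $v_i\in T_yY$.

Finally, let $\Phi$ be a smooth semialgebraic embedding of $\mathcal X'$ in a cube $[-1,1]^{n_1}$. Such an embedding exists, because projective space embeds in the space of Hermitian matrices. As $dz_{J_0}$ is a smooth $m$-form on $\Delta$, the number $|dz_{J_0}(v_1,\dots,v_m)|$ is bounded on $\Delta''$ by a constant times the $m$-dimensional volume spanned by the vectors $d\Phi(v_i)$. By the Cauchy--Binet formula this volume is at most the sum in \eqref{dom}. Finitely many of the polydiscs $\Delta''$ cover $\mathcal X'$, so the lemma follows.
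\end{proof}

We identify the tangent spaces of $G$ with $\g$ by left translation.

\begin{Lemma}\label{frames}
Let $\psi\ge0$ be an integrable Borel function on $G$. There is a Borel map $x\mapsto\omega(x)\in S_\R$ such that every semialgebraic map $u:W\to[-1,1]^m$, $W\subset G$, satisfies
$$\int_W\psi(x)^{1-m/d}\,\|du(x)\|_{\omega(x)}\,dx\le C\|\psi\|_1^{1-m/d}.$$
The constant depends only on $G$ and on a bound for the complexity of $u$.
\end{Lemma}

\begin{proof}
Up to a null set, $G$ is a finite disjoint union of open sets, each of which is semialgebraically diffeomorphic to $(0,1)^d$ \cite[Proposition 2.9.10]{BCR}. It suffices to work in one such chart. Let $\theta(x)\,dx$ be the Haar measure in the chart, and apply Theorem \ref{gressman} to $\psi_1=\psi\theta$. Put $\omega(x)=\theta(x)^{-1/d}\omega^x$. This basis has Haar volume one, so it belongs to $S_\R$ after a change of sign in one vector if necessary. Moreover
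$$\psi^{1-m/d}\,\|du\|_{\omega(x)}\,\theta=\psi_1^{1-m/d}\,\|du\|_{\omega^x}.$$

We may assume that $W$ has positive measure. The graph of each component $u^j$ has empty interior. It therefore lies in the zero set of a nonzero polynomial $\mathsf P^j(x,t)$ whose degree is bounded in terms of the complexity. We take $\mathsf P^j$ square free. Then the ideal generated by $\mathsf P^j$ and $\partial_t\mathsf P^j$ contains a nonzero polynomial in $x$ alone. After removing a null set from $W$, we may thus assume that $W$ is open, that $u$ is smooth, and that $\partial_t\mathsf P^j(x,u^j(x))\ne0$ on $W$.

For $t\in[-1,1]^m$ let $\mathsf P_t(x)=(\mathsf P^j(x,t_j))_{j\le m}$. At the points where $u=t$ we have $\mathsf P_t=0$, and $d\mathsf P_t^j$ is a nonzero multiple of $du^j$ for each $j$. Hence the set $\Sigma_t=\{u=t,\ \|du\|>0\}$ lies in the nonsingular zero set of $\mathsf P_t$, and on it
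$$\|du\|_{\omega^x}/\|du\|=\|d\mathsf P_t\|_{\omega^x}/\|d\mathsf P_t\|.$$
The coarea formula and Theorem \ref{gressman} now give
\begin{align*}
\int_W\psi_1^{1-m/d}\|du\|_{\omega^x}\,dx
&=\int_{[-1,1]^m}\int_{\Sigma_t}\widetilde\psi_1^{\,1-m/d}\frac{\|du\|_{\omega^x}}{\|du\|}\,d\mathcal H^{d-m}\,dt\\
&\le C\|\psi_1\|_1^{1-m/d}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
We may assume that $f$ is Borel and $\|f\|_{p_m}=1$. Let $\psi=f^{p_m}$, and let $\omega(x)$ be given by Lemma \ref{frames}. For $\omega\in S_\R$ and for $x,x'\in G$ such that $g=x^{-1}x'$ is regular, define
$$R_\omega(x,x')=\sum_{gy=y}\frac{|\det g_y|}{|\det(1-g_y)|}\cdot\frac{\nu_\omega}{\nu_{\omega(x')}}(y).$$
The last factor is the ratio of two norms on the line $\Lambda_\C^mT_yY$. We claim that
\begin{equation}\label{schur}
\int_G\psi(x')^{1-m/d}R_\omega(x,x')\,dx'\le C\qquad\text{for all }x\in G,\ \omega\in S_\R,
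\end{equation}
with $C$ independent of $f$.

The integrand is continuous in $\omega$, so by Fatou's lemma it is enough to prove \eqref{schur} for a dense set of $\omega$. Since $S_\R$ is connected and Zariski dense in $S$, we may assume that $\Omega_\omega=\{y:(\omega,y)\in\Omega\}$ is not empty. Then $Y\setminus\Omega_\omega$ has dimension less than $m$. The elements of $\mathbf G$ which fix one of its points form a constructible set of dimension at most $(m-1)+(d-m)<d$, and this set meets $G$ in a null set. So for almost every $g\in G$ all fixed points of $g$ lie in $\Omega_\omega$.

Order the fixed points of a regular element lexicographically, using a semialgebraic embedding of $Y$ in a Euclidean space. In this way they become finitely many semialgebraic functions of $g$. Let $y(g)$ be one of them. At a point where it is smooth, we differentiate the identity $g\exp(tX)\cdot y(g\exp tX)=y(g\exp tX)$ and get
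$$dy(X)=(1-g_y)^{-1}g_y\,X(y),\qquad X\in\g .$$
Write $\omega'=\omega(x')=(X_1',\dots,X_d')$. Then
$$\nu_\omega\big(dy(X'_{i_1})\wedge\dots\wedge dy(X'_{i_m})\big)=\frac{|\det g_y|}{|\det(1-g_y)|}\cdot\frac{\nu_\omega}{\nu_{\omega'}}(y)\cdot\nu_{\omega'}\big(s_I^{\omega'}(y)\big).$$
We estimate the left side by \eqref{dom}, take the $\ell^2$ norm in $I$, and use \eqref{nu} for $\omega'$. This gives, for almost every $x'$,
$$\frac{|\det g_y|}{|\det(1-g_y)|}\cdot\frac{\nu_\omega}{\nu_{\omega(x')}}(y)\le C\sum_J\|du_J(x')\|_{\omega(x')},$$
where $u_J(x')=\big(\Phi^j(\omega,y(x^{-1}x'))\big)_{j\in J}$. The maps $u_J$ take values in $[-1,1]^m$. As $x$ and $\omega$ vary they form a semialgebraic family, so their complexity is bounded. Lemma \ref{frames} now yields \eqref{schur}.

Put $R(x,x')=R_{\omega(x)}(x,x')$. The elements $g$ and $g^{-1}$ have the same fixed points, and $|\det g_y^{-1}|/|\det(1-g_y^{-1})|=1/|\det(1-g_y)|$. Therefore
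$$R(x',x)=\sum_{gy=y}\frac1{|\det(1-g_y)|}\cdot\frac{\nu_{\omega(x')}}{\nu_{\omega(x)}}(y).$$
Comparing with \eqref{kappa}, we obtain from the Cauchy--Schwarz inequality
$$\kappa_Y(x^{-1}x')\le R(x,x')^{1/2}R(x',x)^{1/2}.$$
Since $f=\psi^{1-m/(2d)}$, it follows that $f(x)f(x')\kappa_Y(x^{-1}x')$ is at most
$$\Big[\psi(x)\psi(x')^{1-m/d}R(x,x')\Big]^{1/2}\Big[\psi(x')\psi(x)^{1-m/d}R(x',x)\Big]^{1/2}.$$
By \eqref{schur}, each bracket has integral at most $C\|\psi\|_1=C$ over $G\times G$. One more application of the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We return to a group $G$ with finite center. To reach the exponents near $2$ we combine the Plancherel theorem with Proposition \ref{conv} for the smaller flag varieties.

\begin{Lemma}\label{near2}
For every $\theta\in(0,1)$ there is a constant $C_\theta$ such that, for all $P$ and $\delta$, all $\lambda\in\fa^*$ and all $f\in C_c^\infty(G)$,
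\begin{equation}\label{neartwo}
\|\pi_{\delta,\lambda}(f)\|_{\HS}\le C_\theta\,\|f\|_2^{1-\theta}\big(\|f\|_1+\|f\|_2\big)^\theta .
\end{equation}
\end{Lemma}

\begin{proof}
If $P=G$ this follows from \eqref{planch}, so let $P\ne G$. We first show that
\begin{equation}\label{gain}
|D(g)|^{-1/2}e^{\sigma(g)/2}\le C\sum_{Y\ \rm balanced}\kappa_Y(g)
\end{equation}
for regular $g$. If $\sigma(g)\le1$, the term $Y=\mathcal B$ suffices. Otherwise choose a root $\beta$ with $\log|\beta(g)|=\sigma(g)$, so that $w_\beta(g)\ge2\sinh(\sigma(g)/2)\ge ce^{\sigma(g)/2}$.

Suppose that $\g_\C$ is simple. Take a Borel subalgebra $\mathfrak b$ for which $\beta$ is a simple root. Then $\mathfrak b+\g_{-\beta}$ is a parabolic subalgebra fixed by $g$, and its term in \eqref{kappa} is $|D(g)|^{-1/2}w_\beta(g)$.

If $\g_\C$ is not simple, the conjugate root $\bar\beta$ belongs to the other ideal and satisfies $\bar\beta(g)=\overline{\beta(g)}$. Take $\mathfrak b$ for which both roots are simple. The class of $\mathfrak b+\g_{-\beta}+\g_{-\bar\beta}$ is balanced, and its term is $|D(g)|^{-1/2}w_\beta(g)^2$. This proves \eqref{gain}.

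Now let $f\ne0$, and put $Q_0=\|f\|_2^2$, $Q_1=(\|f\|_1+\|f\|_2)^2$ and
$$F(\lambda)=\int_G\int_G\overline{f(x)}f(x')\,\Theta_{\delta,\lambda}(x^{-1}x')\,dx\,dx' .$$
The function $F$ is entire, and $F(\lambda)=\|\pi_{\delta,\lambda}(f)\|_{\HS}^2$ for real $\lambda$. All the exponents $p_m$ lie between $1$ and $2$. Hence \eqref{tube}, \eqref{gain} and Proposition \ref{conv} give $|F(\lambda)|\le CQ_1$ for $|\operatorname{Im}\lambda|\le\varepsilon_0$. By Cauchy's estimates, the derivatives of $F$ of order $j$ are bounded on $\fa^*$ by $C_jQ_1$.

Fix $\lambda_0\in\fa^*$, an integer $j\ge1$ and $0<\tau\le1$. Let $T$ be the Taylor polynomial of $F$ at $\lambda_0$ of degree $j-1$. Then $|F-T|\le C_j\tau^jQ_1$ on the ball of radius $\tau$ about $\lambda_0$ in $\fa^*$. This ball contains a ball $B'$ of radius $c\tau$ whose distance from $\mathcal W$ is at least $c\tau$. By \eqref{planch} the mean of $F$ over $B'$ is at most $C\tau^{-k_1}Q_0$, where $k_1=k_0+\dim\fa$.

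All norms on the polynomials of degree less than $j$ are equivalent. After rescaling, this shows that $|T(\lambda_0)|$ is at most $C_j$ times the mean of $|T|$ over $B'$. Consequently
$$F(\lambda_0)=T(\lambda_0)\le C_j\big(\tau^{-k_1}Q_0+\tau^jQ_1\big).$$
The choice $\tau=(Q_0/Q_1)^{1/(j+k_1)}$ gives \eqref{neartwo} with $\theta=k_1/(j+k_1)$. Since $j$ is arbitrary and $Q_0\le Q_1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Sufficiency.} Let $\pi=\pi_{\delta,\lambda}$ with $\lambda$ real. By \eqref{TT}, \eqref{real} and Proposition \ref{conv} for $Y=\mathcal B$,
\begin{equation}\label{end}
\|\pi(f)\|_{\HS}\le C\|f\|_{p_{m_0}},\qquad f\in C_c^\infty(G),
\end{equation}
with $C$ depending only on $G$. By approximation, \eqref{end} extends to $L^1\cap L^{p_{m_0}}$ and \eqref{neartwo} extends to $L^1\cap L^2$.

Let $p_{m_0}\le p<2$, and let $f\in L^1\cap L^p$ with $\|f\|_p=1$. Write $f=f_*+\sum_{j\ge0}f_j$, where $f_*$ is the part of $f$ on $\{|f|>1\}$ and $f_j$ is the part on $\{2^{-j-1}<|f|\le2^{-j}\}$. The series converges in $L^1$, and
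$$\|f_*\|_{p_{m_0}}\le1,\qquad\|f_j\|_2\le2^{-j(1-p/2)},\qquad\|f_j\|_1\le2^{(j+1)(p-1)}.$$
We apply \eqref{end} to $f_*$ and \eqref{neartwo} to each $f_j$, and obtain
$$\|\pi(f)\|_{\HS}\le C+C_\theta\sum_{j\ge0}2^{-j[(1-\theta)(1-p/2)-\theta(p-1)]}.$$
The sum is finite if $\theta$ is small. Every irreducible tempered representation is a direct summand of such a $\pi$, so the sufficiency in i) is proved.

Now let $P=MAN$ be minimal and put $n=\dim N$. Then $\delta$ is finite dimensional, and \eqref{char} gives $|\Theta_{\delta,\lambda}|\le(\dim\delta)\,\kappa_{Y_P}$ for real $\lambda$. By Proposition \ref{conv}, \eqref{rest} holds for $p=p_n$. We have just proved it for $p_{m_0}\le p<2$. By interpolation it holds for $p_n\le p<2$, which is the range in ii).

\emph{Necessity.} Let $P$ be minimal and $\pi=\pi_{\delta,\lambda}$. If \eqref{rest} held for some $p\ge2$, then all matrix coefficients of $\pi$ would belong to $L^{p'}\cap L^\infty\subset L^2$. This is impossible, because a principal series representation contains no square integrable representation.

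For the other restriction on $p$ we realize $\pi$ on $L^2(\bar N,V_\delta)$:
$$\pi(g)\xi(\bar n)=e^{-(i\lambda+\rho)(\log a)}\,\delta(\gamma)^{-1}\xi(\bar n'),\qquad g^{-1}\bar n\in\bar n'\gamma aN,\quad\gamma\in M,\ a\in A .$$
Let $B_\varepsilon$ be the ball of radius $\varepsilon$ about the identity of $G$. If $g\in B_\varepsilon$ and $\bar n$ lies in a fixed cube in exponential coordinates, then $\bar n'$, $\gamma$ and $a$ are within $O(\varepsilon)$ of $\bar n$, $e$ and $e$ respectively.

Choose in this cube about $\varepsilon^{-n}$ disjoint cubes of side $C_1\varepsilon$, where $C_1$ is a large constant. Multiply their normalized characteristic functions by the vectors of an orthonormal basis of $V_\delta$. This produces an orthonormal system $(\xi_j)$ with at least $c\,\varepsilon^{-n}\dim\delta$ elements. There is a constant $c_1>0$ such that $\operatorname{Re}\langle\pi(g)\xi_j,\xi_j\rangle\ge1/2$ on $B_\varepsilon$ whenever $\varepsilon(1+|\lambda|+\|d\delta\|)\le c_1$.

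For $f=\chi_{B_\varepsilon}$ we have $\|f\|_1\asymp\varepsilon^d$ and $\|f\|_p\asymp\varepsilon^{d/p}$. The Schatten norm of order $s$ dominates the $\ell^s$ norm of the diagonal entries. Hence, for $2\le s<\infty$,
\begin{equation}\label{lower}
\frac{\|\pi(f)\|_{S^s}}{\|f\|_p}\ge c\,\varepsilon^{d/p'}\big(\varepsilon^{-n}\dim\delta\big)^{1/s}.
\end{equation}
Take $s=2$, keep $\delta$ and $\lambda$ fixed, and let $\varepsilon\to0$. Then \eqref{rest} forces $p'\le2d/n$, which proves ii).

For i), fix a regular $\lambda$, so that $\pi_{\delta,\lambda}$ is irreducible for every $\delta$ by Bruhat's theorem. The compact group $M$ has $m_0-n$ positive roots. By Weyl's dimension formula there is, for each small $\varepsilon$, an irreducible $\delta$ with
$$\|d\delta\|\le c_1/(2\varepsilon),\qquad\dim\delta\ge c\,\varepsilon^{-(m_0-n)}.$$
With this choice the right side of \eqref{lower} is at least $c\,\varepsilon^{d/p'-m_0/s}$. For $s=2$, a uniform bound forces $p'\le2d/m_0=4+4/h$.
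\end{proof}

\section{Some consequences}
We begin with the Kunze--Stein phenomenon. In terms of representations it is the case $s=\infty$ of the following theorem, where $S^\infty$ denotes the space of bounded operators.

\begin{Theorem}\label{schatten}
Let $2\le s\le\infty$ and $1\le p\le\infty$. The inequality
$$\|\pi(f)\|_{S^s}\le C\|f\|_{L^p(G)},\qquad f\in L^1(G)\cap L^p(G),$$
holds with one constant for all irreducible tempered $\pi$ if and only if $2<p'\le2s(1+1/h)$.
\end{Theorem}

\begin{proof}
Note that $2s(1+1/h)=sd/m_0$. If $2<p'\le2d/m_0$, the inequality follows from Theorem \ref{main}, because $S^2\subset S^s$. For larger $p'$ we interpolate between \eqref{end} and the trivial bound $\|\pi(f)\|_{S^\infty}\le\|f\|_1$. This gives the inequality for $s=p'm_0/d$, and hence for all larger $s$. The necessity of both conditions was shown in the proof of Theorem \ref{main}.
\end{proof}

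The Poisson transform of an $L^2$ function is a single matrix coefficient of $\pi_\lambda$. The dual form of Theorem \ref{main} bounds arbitrary orthogonal sums of matrix coefficients. It also bounds the spectral projection $f\mapsto f*\Theta_\pi$, which is the counterpart on $G$ of convolution with a spherical function.

\begin{Corollary}
Let $2<q\le4+4/h$. There is a constant $C_q$ with the following properties. For every irreducible tempered $\pi$, all orthonormal systems $(v_j)$ and $(w_j)$, and all $(c_j)\in\ell^2$ with finitely many nonzero terms,
$$\Big\|\sum_jc_j\langle\pi(\cdot)v_j,w_j\rangle\Big\|_{L^q(G)}\le C_q\Big(\sum_j|c_j|^2\Big)^{1/2}.$$
Moreover $\|f*\Theta_\pi\|_{L^q(G)}\le C_q\|f\|_{L^{q'}(G)}$ for $f\in C_c^\infty(G)$.
\end{Corollary}

\begin{proof}
The integral of the sum against a test function $f$ is $\sum_jc_j\langle\pi(f)v_j,w_j\rangle$, whose modulus is at most $\|c\|_{\ell^2}\|\pi(f)\|_{\HS}$. The integral of $f*\Theta_\pi$ against a test function $f_1$ is $\tr(\pi(\check f)\pi(f_1))$, where $\check f(x)=f(x^{-1})$. Its modulus is at most $\|\pi(\check f)\|_{\HS}\|\pi(f_1)\|_{\HS}$. Both assertions now follow from Theorem \ref{main}.
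\end{proof}

\begin{Remark}{\em
For complex $G$ every irreducible tempered representation is a minimal principal series. In that case Theorem \ref{main} gives the exact range for each individual $\pi$.

Two questions are not settled here. We do not determine the exact range for every individual tempered representation of a real group, for instance for a given discrete series representation. Nor do we know whether, in real rank one and for $\lambda\ne0$, the inequality \eqref{rest} holds with the $L^{2,1}(G)$ norm on the right, as it does on $G/K$ by \cite{Ku}.}
\end{Remark}

\noindent{\bf Comment regarding the Euclidean Fourier transform on $\g$:}
Proposition \ref{conv} also gives a Euclidean restriction theorem, for varieties of codimension $r$. When $\g=\mathfrak{sl}(2,\R)$ it reduces to the case $p=6/5$ of Strichartz's theorem \cite{St} in $\R^3$.

\begin{Theorem}
Let $\mathcal O\subset\g^*$ be a semisimple or nilpotent coadjoint orbit of the maximal dimension $d-r$, with invariant measure $\mu_{\mathcal O}$. Then
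$$\Big(\int_{\mathcal O}|\widehat f|^2\,d\mu_{\mathcal O}\Big)^{1/2}\le C_{\mathcal O}\|f\|_{L^p(\g)},\qquad p=\frac{4h+4}{3h+4},\quad f\in C_c^\infty(\g).$$
If $\mathcal O$ is nilpotent, no other value of $p$ is possible.
\end{Theorem}

\begin{proof}
Let $D_\g(X)$ be the coefficient of $t^r$ in $\det(t-\operatorname{ad}X)$. It is homogeneous of degree $2m_0$. By Harish-Chandra's results (see \cite[Part I]{Va}), $\widehat\mu_{\mathcal O}$ is a locally integrable function and $|D_\g|^{1/2}\widehat\mu_{\mathcal O}$ is bounded. It is therefore enough to prove that
\begin{equation}\label{alg}
\int_\g\int_\g|f(X)f(X')|\,|D_\g(X'-X)|^{-1/2}\,dX\,dX'\le C\|f\|_{p_{m_0}}^2 .
\end{equation}

For small $\varepsilon$ define $f_\varepsilon$ on $G$ by $f_\varepsilon(\exp\varepsilon X)=|f(X)|$ for $X\in\operatorname{supp}f$, and by zero elsewhere. Apply Proposition \ref{conv} with $Y=\mathcal B$ to $f_\varepsilon$. As $\varepsilon\to0$ we have
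$$\varepsilon^{-2m_0}\big|D\big(\exp(-\varepsilon X)\exp(\varepsilon X')\big)\big|\longrightarrow|D_\g(X'-X)|$$
and $\|f_\varepsilon\|_{p_{m_0}}^2\asymp\varepsilon^{2d-m_0}\|f\|_{p_{m_0}}^2$. Dividing by $\varepsilon^{2d-m_0}$ and using Fatou's lemma, we obtain \eqref{alg}.

If $\mathcal O$ is nilpotent, then $\mu_{\mathcal O}(tE)=t^{m_0}\mu_{\mathcal O}(E)$ for $t>0$. Dilating $f$ then shows that $p=p_{m_0}$ is necessary.
\end{proof}

\end{document}
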